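\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\usepackage{fullpage}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\FN}{F_{N}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calV}{\mathcal{V}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\I}[1]{\langle #1 \rangle}
\newcommand{\Ch}{\mathsf{C}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\CAT}{CAT}
\DeclareMathOperator{\Hess}{Hess}
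\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{Negatively curved spaces for atoroidal subgroups of $\Out(\FN)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a combination theorem that produces $\CAT(-1)$ spaces for extensions of free groups. It shows that the extension of $\FN$ by large powers of independent atoroidal elements, or by a random subgroup of $\Out(\FN)$, acts geometrically on a $\CAT(-1)$ space. Moreover, for each $k$, any subgroup of $\Out(\FN)$ with hyperbolic extension has a finite index subgroup all of whose $k$--generated subgroups have $\CAT(-1)$ extensions.
\end{abstract}

\maketitle

\section*{Introduction}

Let $S$ be a closed orientable surface of genus at least two. Thurston's theorem on the mapping torus of a pseudo-Anosov homeomorphism of $S$ gives more than a word hyperbolic fundamental group: it gives a metric that is negatively curved at every point~\cite{Th}. Mosher showed that the coarse half of this statement extends to the free group generated by large powers of several independent pseudo-Anosov classes~\cite{Mos97}. His proof uses the combination theorem of Bestvina--Feighn~\cite{BF}, which provides no local geometry.

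The theory for a free group $\FN$ has developed along the coarse route. A subgroup $\Gamma < \Out(\FN)$ has a preimage $E_{\Gamma} < \Aut(\FN)$, which is an extension
\[
1 \to \FN \to E_{\Gamma} \to \Gamma \to 1 .
\]
An outer automorphism is \emph{atoroidal} if it has no nontrivial periodic conjugacy class. For infinite cyclic $\Gamma$, the group $E_{\Gamma}$ is hyperbolic exactly when the generator is atoroidal~\cite{BF,Bri}. Clay--Uyanik proved that a subgroup contains such an element unless it virtually fixes a nontrivial conjugacy class, and they determined which subgroups contain purely atoroidal free groups~\cite{CU}. Hyperbolic extensions by non-abelian free groups come from large powers of independent atoroidal elements~\cite{BFH,KLping,Uya}, from the action on the free factor graph~\cite{DT}, and from random walks~\cite{TT}.

Call a group $\CAT(\kappa)$ if it acts properly and cocompactly by isometries on a proper $\CAT(\kappa)$ space. The metric counterpart of Thurston's theorem would say that these extensions are $\CAT(-1)$. This does not follow from hyperbolicity, since a recent preprint constructs a hyperbolic group that is not $\CAT(0)$~\cite{OAI}. Nor does the structure of an extension guarantee nonpositive curvature, since Gersten found a free-by-cyclic group that is not $\CAT(0)$~\cite{Ger}. The closest positive results use cube complexes. Hagen--Wise cubulated hyperbolic free-by-cyclic groups, which are therefore $\CAT(0)$~\cite{HW}, and Manning--Mj--Sageev cubulated a particular family of surface-by-free groups~\cite{MMS}.

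Our first result applies inside every hyperbolic extension.

\begin{mainthm}\label{th:local}
Let $\Gamma < \Out(\FN)$ be a subgroup such that $E_{\Gamma}$ is hyperbolic, and let $k \geq 1$. There is a finite index subgroup $\Gamma' < \Gamma$ such that $E_{H}$ is $\CAT(-1)$ for every subgroup $H < \Gamma'$ generated by at most $k$ elements.
\end{mainthm}

An atoroidal element $\varphi$ has an attracting simplex $\Delta_{+}(\varphi)$ and a repelling simplex $\Delta_{-}(\varphi)$ in the space of projectivized geodesic currents~\cite{Uya}. We call atoroidal elements $\varphi_{1},\ldots,\varphi_{k}$ \emph{independent} if their $2k$ simplices are pairwise disjoint. They need not be fully irreducible.

\begin{mainthm}\label{th:powers}
Let $N \geq 3$.
\begin{enumerate}
\item If $\varphi \in \Out(\FN)$ is atoroidal, then $\FN \rtimes_{\varphi} \ZZ$ is $\CAT(-1)$.
\item If $\varphi_{1},\ldots,\varphi_{k}$ are independent atoroidal elements, then for all sufficiently large $n_{1},\ldots,n_{k}$ the group $\Gamma = \I{\varphi_{1}^{n_{1}},\ldots,\varphi_{k}^{n_{k}}}$ is free of rank $k$ and $E_{\Gamma}$ is $\CAT(-1)$.
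\end{enumerate}
\end{mainthm}

In particular, the alternative of Clay--Uyanik takes a metric form: a subgroup of $\Out(\FN)$ either virtually fixes a nontrivial conjugacy class or contains an element whose mapping torus is $\CAT(-1)$. Negative curvature is also the generic behavior.

\begin{mainthm}\label{th:random}
Let $N \geq 3$. Let $\nu$ be a probability measure on $\Out(\FN)$ whose support generates, as a semigroup, a subgroup containing two independent atoroidal fully irreducible elements. Let $\Gamma_{n}$ be generated by the positions at time $n$ of $k$ independent $\nu$--random walks. The probability that $E_{\Gamma_{n}}$ is $\CAT(-1)$ tends to $1$ as $n \to \infty$.
\end{mainthm}

These results rest on a combination theorem. Suppose that a finitely generated free group $\Gamma$ acts on $\FN$ by automorphisms. A \emph{$(d,\Lambda)$--flaring tree} is a tree $\calT$ with all valences between $2$ and $d$, together with a free cocompact action of $\Gamma$ and an equivariant assignment of a basis $A_{v}$ of $\FN$ to each vertex $v$, such that
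\[
\max\bigl\{ \|g\|_{v'}, \|g\|_{v''} \bigr\} \geq \Lambda \|g\|_{v}
\]
for all $g \in \FN$ and all distinct neighbors $v',v''$ of any vertex $v$. Here $\|g\|_{v}$ is the cyclically reduced length of $g$ in the basis $A_{v}$.

\begin{mainthm}\label{th:combination}
For each $d \geq 2$ there is a constant $\Lambda_{d}$ with the following property. If $N \geq 2$ and an action of a finitely generated free group $\Gamma$ on $\FN$ has a $(d,\Lambda_{d})$--flaring tree, then $\FN \rtimes \Gamma$ acts properly and cocompactly on a proper, finite dimensional $\CAT(-1)$ space.
\end{mainthm}

The constant $\Lambda_{d}$ depends neither on $N$ nor on the automorphisms. It does depend on $d$, and for this reason we do not settle whether \emph{every} hyperbolic extension of $\FN$ is $\CAT(-1)$, or even $\CAT(0)$. The subgroup $\Gamma'$ in Theorem~\ref{th:local} will in general need more than $k$ generators.

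The proof uses no cubulation. We first replace $\calT$ by a convex subset of a real hyperbolic space and average the word metrics on $\FN$ so that flaring becomes a pointwise convexity inequality. Next, to each element of $\FN$ we associate a bundle of Euclidean balls over this base, which we call a tube. The convexity inequality controls the curvature of a tube only in the directions that come from pairs of group elements. A potential function corrects the remaining directions. Finally, we glue the tubes along convex subsets in the pattern of a Cayley tree of $\FN$. This tree has to change as one moves in the base. We vary the radii of the gluing sets so that each Nielsen move happens at a place where it has no effect on the resulting space.

Several ingredients are adapted from elsewhere. The Euclidean model for $\FN$ is a finite dimensional quotient of Haagerup's embedding of a tree~\cite{Haa}. The passage from convexity to curvature extends the warped product computation of Bishop--O'Neill~\cite{BO}. The potential is a version of Fitzpatrick's function from the theory of monotone operators~\cite{Fit}.

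\medskip

\noindent {\bf Organization of paper.} Section~\ref{sec:prelim} fixes notation and recalls facts about curvature. Section~\ref{sec:weights} converts flaring into convexity. The tubes are built in Section~\ref{sec:tubes} and glued in Section~\ref{sec:gluing}, which completes the proof of Theorem~\ref{th:combination}. Theorems~\ref{th:local}, \ref{th:powers} and~\ref{th:random} are deduced in Section~\ref{sec:proof}.


\section{Extensions and curvature}\label{sec:prelim}

\subsection{Extensions}\label{subsec:extensions}

We write $F = \FN$, where $N \geq 2$. Until Section~\ref{sec:proof}, $\Gamma$ is a finitely generated free group acting on $F$ by automorphisms, and $E = F \rtimes \Gamma$. The group $E$ acts on the set $F$ by $g\gamma \cdot x = g\gamma(x)$. It acts on any $\Gamma$--space through the projection to $\Gamma$.

Since $\Gamma$ is free, every homomorphism $\Gamma \to \Out(F)$ lifts to such an action. If $E$ is $\CAT(-1)$, then it contains no $\ZZ^{2}$. In that case $\Gamma \to \Out(F)$ is injective and $E$ is isomorphic to the extension $E_{\Gamma}$ of the introduction.

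For a basis $A_{v}$ we write $|g|_{v}$ for word length and $d_{v}(x,z) = |x^{-1}z|_{v}$ for the distance in the Cayley tree $T_{v}$.

\subsection{Upper curvature bounds}\label{subsec:cat}

Fix $\kappa > 0$. We use three standard facts.
\begin{enumerate}
\item In a Riemannian manifold of sectional curvature at most $-\kappa$, sufficiently small closed balls about any point are convex and $\CAT(-\kappa)$ \cite[II.1A.6]{BH}.
\item Gluing two complete $\CAT(-\kappa)$ spaces along isometric closed convex subsets gives a $\CAT(-\kappa)$ space in which both pieces are convex \cite[II.11.1]{BH}.
\item A complete, simply connected length space that is locally $\CAT(-\kappa)$ is $\CAT(-\kappa)$ \cite[II.4.1]{BH}.
\end{enumerate}

\subsection{Formulas}

We use the same letter for a symmetric bilinear form and for its quadratic form. Let $\mathbf{g}$ be a Riemannian metric on an open subset of an affine space. For constant vector fields, the Christoffel symbol $\Ch$ is defined by
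\[
2\mathbf{g}(\Ch(\xi,\xi'),\xi'') = \partial_{\xi}\mathbf{g}(\xi',\xi'') + \partial_{\xi'}\mathbf{g}(\xi,\xi'') - \partial_{\xi''}\mathbf{g}(\xi,\xi').
\]
The Hessian of a function is $\Hess \Phi(\xi) = \partial_{\xi}^{2}\Phi - d\Phi(\Ch(\xi,\xi))$. The sectional curvature satisfies
\begin{equation}\label{eq:curvature}
\sec(\xi,\xi')\,|\xi \wedge \xi'|^{2} = \rho(\mathbf{g})(\xi,\xi') + |\Ch(\xi,\xi')|^{2} - \I{\Ch(\xi,\xi),\Ch(\xi',\xi')},
\end{equation}
where $\rho$ is the linear operator on fields of quadratic forms given by
\[
\rho(\mathbf{g})(\xi,\xi') = \partial_{\xi}\partial_{\xi'}\mathbf{g}(\xi,\xi') - \tfrac12 \partial_{\xi}^{2}\mathbf{g}(\xi',\xi') - \tfrac12 \partial_{\xi'}^{2}\mathbf{g}(\xi,\xi).
\]
For a $1$--form $\omega$ put $\mathsf{D}\omega(\xi,\xi') = \partial_{\xi}\omega(\xi') + \partial_{\xi'}\omega(\xi)$. Direct substitution shows that $\rho(\mathsf{D}\omega) = 0$.

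We use the hyperboloid model of $M = \HH^{m}$, with metric $\mathbf{g}_{M}$, and allow $\HH^{1} = \RR$. The restriction to $M$ of a linear function $\ell$ satisfies $\Hess \ell = \ell\, \mathbf{g}_{M}$. If $f$ is a convex $C^{2}$ function vanishing on $(-\infty,0]$, then $tf'(t) \geq f(t)$, and hence
\begin{equation}\label{eq:linear}
\Hess f(\ell) \geq f(\ell)\, \mathbf{g}_{M}.
\end{equation}


\section{From flaring to convexity}\label{sec:weights}

The next definition isolates what the geometric construction needs.

\begin{definition}\label{def:weights}
A \emph{convex system of weights} consists of:
\begin{itemize}
\item a free, proper, isometric action of $\Gamma$ on some $M = \HH^{m}$, and a nonempty closed convex invariant set $B \subseteq M$ with compact quotient;
\item a free $\Gamma$--set $\calV$ with finitely many orbits; and
\item for each $v \in \calV$, a basis $A_{v}$ of $F$ and a smooth compactly supported function $a_{v} \colon M \to [0,\infty)$, both depending equivariantly on $v$.
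\end{itemize}
Let $\mu_{v}(b)$ be the least eigenvalue of $\Hess a_{v}$ at $b$. We require that $\sum_{v} a_{v}^{2} > 0$ on $B$, and that there are constants $0 < c \leq 1$ and $C_{0}$ such that
\begin{equation}\label{eq:weights}
\sum_{v} a_{v}(b)\mu_{v}(b)\,|g|_{v} \geq c\sum_{v} a_{v}(b)^{2}\,|g|_{v} - C_{0} \qquad \text{for all } b \in B,\ g \in F.
\end{equation}
\end{definition}

A compactly supported weight cannot be convex everywhere. The idea in both constructions below is that wherever $a_{v}$ fails to be convex, two convex weights are present on different sides of $v$. By flaring, one of those two terms dominates the term of $v$.

\subsection{A single automorphism}

\begin{proposition}\label{prop:cyclic}
If $\Gamma = \ZZ$ acts by an automorphism $\Phi$ whose outer class is atoroidal, then there is a convex system of weights.
\end{proposition}

\begin{proof}
Choose a smooth function $a$ on $\RR$ that is positive on $(-4,4)$, vanishes elsewhere, and satisfies $a'' \geq a$ outside $(-1,1)$. For instance, for $1 \leq |t| \leq 4$ take
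\[
a(t) = \int_{0}^{4-|t|} \sinh(4-|t|-u)\,e^{-1/u}\,du .
\]
Choose $C, c_{0} > 0$ so that $aa'' - \frac12 a^{2} \geq -C$ everywhere and $a \geq c_{0}$ on $[-3,3]$. Put $\Lambda = 2C/c_{0}^{2}$.

By Brinkmann's theorem~\cite{Bri} there are $\lambda > 1$ and $n$ such that $\max\{|\Phi^{n}g|,|\Phi^{-n}g|\} \geq \lambda|g|$ for all $g$, where length is measured in a fixed basis $A$. This inequality iterates, so after replacing $n$ by a multiple we may assume $\lambda \geq \Lambda$. Let $1 \in \ZZ$ act on $B = M = \RR$ as translation by $2/n$. Put $\calV = \ZZ$, $A_{v} = \Phi^{v}(A)$ and $a_{v}(b) = a(b - 2v/n)$.

Fix $b$, and call $v$ \emph{central} if $|b - 2v/n| < 1$. If $v$ is not central, then $\mu_{v}(b) \geq a_{v}(b)$. If $v$ is central, then $v \pm n$ are not central and $a_{v \pm n}(b) \geq c_{0}$. The indices $v \pm n$ arising from central $v$ are all distinct. Therefore
\[
\sum_{v} \bigl(a_{v}\mu_{v} - \tfrac12 a_{v}^{2}\bigr)|g|_{v} \geq \sum_{v \text{ central}} \Bigl( \tfrac12 c_{0}^{2}\bigl(|g|_{v-n} + |g|_{v+n}\bigr) - C|g|_{v} \Bigr) \geq 0. \qedhere
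\]
\end{proof}

\subsection{Flaring trees}

A convex function on a tree can decrease in only one direction at each vertex. To make room for the weights, we replace each vertex by a truncated hyperbolic simplex.

\begin{proposition}\label{prop:tree}
For each $d \geq 2$ there is a constant $\Lambda_{d}$ such that every action with a $(d,\Lambda_{d})$--flaring tree has a convex system of weights.
\end{proposition}

\begin{proof}
Let $\calT$ be a $(d,\Lambda)$--flaring tree, and let $\calV$ be its vertex set.

\emph{The base.} Put $L = 9d$. The form $Q = \sum_{i} m_{i}^{2} - L\sum_{i \neq j} m_{i}m_{j}$ on $\RR^{d}$ has signature $(d-1,1)$. Let $M$ be the sheet of $\{Q = -1\}$ on which $\sum_{i} m_{i} > 0$. This sum has a positive lower bound on $M$. Write $n_{i} = \sum_{j \neq i} m_{j}$. The standard basis vectors satisfy $Q(e_{i}) = 1$ and $Q(e_{i},e_{j}) = -L$. It follows that the half-spaces $\{m_{i} \geq Ln_{i}\}$ of $M$ are pairwise disjoint and at positive distance from each other. The polytope
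\[
\Pi = \{ 0 \leq m_{i} \leq Ln_{i} \text{ for all } i \} \subset M
\]
is compact, because its cone is spanned by the timelike vectors $Le_{i} + e_{j}$, $i \neq j$. The reflection in $\{m_{i} = Ln_{i}\}$ replaces $m_{i}$ by $2Ln_{i} - m_{i}$ and keeps the other coordinates.

At each vertex of $\calT$, label the outgoing edges by distinct elements of $\{1,\ldots,d\}$, in a $\Gamma$--invariant way. Attach the standard coordinates to one vertex and propagate them as follows. To cross an edge whose label is $i$ at its origin and $j$ at its terminus, apply the $i$th reflection and then exchange the coordinates $i$ and $j$. Crossing back undoes this operation. Thus every vertex $v$ gets a system of coordinates on $M$, and there is an isometric action of $\Gamma$ on $M$ for which these systems are equivariant.

For a neighbor $v'$ of $v$, let $m_{vv'}$ be the coordinate at $v$ given by the label of the edge to $v'$, and let $n_{vv'}$ be the sum of the other coordinates. Let $m_{v}$ be the sum of all coordinates at $v$. Coordinates that correspond to no edge are called \emph{unused}. By construction
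\begin{equation}\label{eq:transition}
n_{v'v} = n_{vv'}, \qquad m_{v'v} = 2Ln_{vv'} - m_{vv'},
\end{equation}
and the remaining $d-1$ coordinates at $v$ and at $v'$ agree up to order.

The regions $\Omega_{v} = \{ m_{vv'} \leq Ln_{vv'} \text{ for all neighbors } v' \}$ form a locally finite tiling of $M$ dual to $\calT$. Hence $\Gamma$ acts freely and properly. Let $\Delta_{v}$ be the convex set on which all coordinates at $v$ are nonnegative and the unused ones have sum at most $m_{v}/L$. Put $P_{v} = \Delta_{v} \cap \Omega_{v}$. It is nonempty, as one sees by taking the used coordinates equal and the others zero. In the coordinates at $v$ it is a closed subset of $\Pi$.

Let $b \in P_{u}$, let $v \neq u$, and let $v'$ be the neighbor of $v$ in the direction of $u$. Then $m_{vv'}(b) \geq Ln_{vv'}(b)$. By \eqref{eq:transition} and induction on the distance from $u$ to $v$, we get $b \in \Delta_{v}$. Consequently
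\[
B = \bigcup_{u} P_{u} = \bigcap_{v} \Delta_{v}
\]
is closed, convex, invariant and cocompact.

\emph{The weights.} Consider the linear functions $\ell_{vv'} = m_{v'v} - 2n_{v'v}/L$. Fix a smooth convex function $f$ that vanishes exactly on $(-\infty,0]$. Fix a smooth function $\theta \geq 0$ that vanishes on $(-\infty,1/2]$ and equals $1$ on $[3/5,\infty)$. Choose equivariantly smooth compactly supported functions $\zeta_{v} \geq 0$ that equal $1$ near $P_{v}$ and near the tiles of the neighbors of $v$. Define
\[
a_{v} = \zeta_{v} \sum_{v' \text{ adjacent to } v} \theta(m_{vv'}/m_{v})\, f(\ell_{vv'}).
\]

Let $b \in P_{u}$ and let $v \neq u$, with $v'$ as above. Near $b$ we have $a_{v} = \zeta_{v} f(\ell_{vv'})$. If $v' \neq u$, let $v''$ be the next vertex toward $u$. At $b$ we have
\[
m_{v'v} \leq n_{v'v''} \leq m_{v'v''}/L \leq n_{v'v}/L ,
\]
and $n_{v'v} > 0$ since $b$ is timelike. So $\ell_{vv'}(b) < 0$, and $a_{v}$ vanishes near $b$. If instead $v$ is adjacent to $u$, then $a_{v} = f(m_{uv} - 2n_{uv}/L)$ near $b$, and $\mu_{v}(b) \geq a_{v}(b)$ by \eqref{eq:linear}. If moreover $m_{uv}(b) \geq m_{u}(b)/(4d)$, then $\ell_{vu}(b) \geq m_{u}(b)/(36d)$. In that case $a_{v}(b) \geq c_{d}$ for some $c_{d} > 0$ depending only on $d$. At least one neighbor of $u$ has this property, so $\sum_{v} a_{v}^{2} > 0$ on $B$.

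\emph{The inequality.} If $m_{uv}(b) \geq \frac23 m_{u}(b)$ for some neighbor $v$, then $a_{u} = f(\ell_{uv})$ near $b$. Hence $\mu_{u}(b) \geq a_{u}(b)$ as well, and \eqref{eq:weights} holds at $b$.

Otherwise, the used coordinates at $u$ other than the largest one have sum at least $(\frac13 - \frac1L)m_{u} \geq \frac14 m_{u}$. So two distinct neighbors $v',v''$ of $u$ have weight at least $c_{d}$ at $b$. Near $P_{u} \subseteq \Pi$ the function $a_{u}$ is given by one of finitely many formulas determined by $d$. Thus $a_{u}\mu_{u} - \frac12 a_{u}^{2} \geq -C_{d}$ on $P_{u}$, where $C_{d} > 0$ depends only on $d$. Any reduced word becomes cyclically reduced after appending at most one letter. Flaring therefore gives $|g|_{v'} + |g|_{v''} \geq \Lambda|g|_{u} - C$, with $C$ independent of $g$ and $u$. We obtain
\[
\sum_{v} \bigl(a_{v}\mu_{v} - \tfrac12 a_{v}^{2}\bigr)|g|_{v} \geq \bigl(\tfrac12 c_{d}^{2}\Lambda - C_{d}\bigr)|g|_{u} - \tfrac12 c_{d}^{2}C .
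\]
So $\Lambda_{d} = 2C_{d}/c_{d}^{2}$ has the required property.
\end{proof}


\section{Negatively curved tubes}\label{sec:tubes}

In this section and the next, we fix a convex system of weights.

\subsection{A Euclidean model for the fiber}\label{subsec:model}

Let $F' < F$ be a characteristic subgroup of finite index, to be chosen later. The graphs $F' \backslash T_{v}$ are all isomorphic. By residual finiteness, their girth can be made as large as we wish. A constant is called \emph{uniform} if it depends only on the system of weights, and in particular not on $F'$.

Let $I \subset \RR F$ be the augmentation ideal, and let $J$ be the span of the elements $(g-1)u$ with $g \in F'$ and $u \in I$. Put
\[
V = I/J, \qquad \Aff = (1 + I)/J.
\]
Then $\Aff$ is an affine space over $V$. The action of $E$ on the set $F$ induces an affine action on $\Aff$. We write $\bar x \in \Aff$ for the image of $x \in F$.

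For each $v \in \calV$, the boundary map identifies the finite real $1$--chains of $T_{v}$ with $I$. So it identifies $V$ with the space of $1$--chains of the finite graph $F' \backslash T_{v}$. Let $G_{v}$ be the inner product on $V$ for which the edges of this graph are orthonormal. The family $(G_{v})$ is $E$--equivariant. A geodesic that is shorter than the girth projects to an embedded path, so
\begin{equation}\label{eq:girth}
G_{v}(\bar z - \bar x) = d_{v}(x,z) \quad \text{if $d_{v}(x,z)$ is less than the girth.}
\end{equation}

In the coordinates $V \cong \RR[F/F']^{N}$ given by two bases $A_{v}$ and $A_{v'}$, the change of coordinates is multiplication by a matrix over the group ring. Its entries contain, in total, at most $\sum_{a \in A_{v'}} |a|_{v}$ terms of the form $\pm g$. Each term defines an operator of norm one. Hence $G_{v}$ and $G_{v'}$ are comparable, with constants independent of $F'$.

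For $b \in M$ define
\[
G_{b} = \sum_{v} a_{v}(b)^{2} G_{v}, \qquad q_{b} = \sum_{v} a_{v}(b)\mu_{v}(b)\, G_{v}, \qquad d_{b} = \sum_{v} a_{v}(b)^{2} d_{v}.
\]
For $b$ in a small metric neighborhood of $B$, the form $G_{b}$ is an inner product, with norm $|\cdot|_{b}$, and $d_{b}$ is a proper metric on $F$. By cocompactness there is a uniform $K_{0}$ such that, for these $b$,
\begin{equation}\label{eq:compare}
G_{v} \leq K_{0}G_{b} \quad \text{and} \quad d_{v} \leq K_{0}d_{b} \qquad \text{whenever } \dist(b,\supp a_{v}) \leq 1.
\end{equation}

The coefficients $a_{v}^{2}$ and $a_{v}\mu_{v}$ are continuous. Using \eqref{eq:compare}, we may therefore choose the following data independently of $F'$: finitely many $\Gamma$--orbits of points $b_{j} \in B$, an equivariant family of smooth functions $\theta_{j} \geq 0$ supported in small balls about these points, and a closed metric neighborhood $B'$ of $B$ on which $\sum_{j}\theta_{j} = 1$. We take the balls so small that for $b \in \supp \theta_{j}$,
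\begin{equation}\label{eq:net}
\tfrac12 G_{b_{j}} \leq G_{b} \leq 2G_{b_{j}}, \qquad \tfrac12 d_{b_{j}} \leq d_{b} \leq 2d_{b_{j}}, \qquad q_{b} \geq q_{b_{j}} - \tfrac{c}{4} G_{b_{j}}.
\end{equation}
We abbreviate $G_{b_{j}}$, $d_{b_{j}}$ and $|\cdot|_{b_{j}}$ to $G_{j}$, $d_{j}$ and $|\cdot|_{j}$.

\subsection{The tubes}\label{subsec:statement}

Given $r, \alpha > 0$, put $\psi(b) = \alpha \sinh^{3}\dist(b,B)$. For $x \in F$ and a function $h$ on $M$, define
\begin{align*}
Z_{x} &= \bigl\{ (b,y) \in \operatorname{int} B' \times \Aff \;:\; |y - \bar x|_{b} < 2r \bigr\}, \\
D(x,h) &= \bigl\{ (b,y) \in B' \times \Aff \;:\; |y - \bar x|_{b}^{2} + \psi(b) \leq (r + h(b))^{2} \bigr\}.
\end{align*}
The rest of this section proves the following statement.

\begin{proposition}\label{prop:tubes}
Let $C_{1} \geq 1$, and let $\calH$ be a finite set of smooth $\Gamma$--invariant functions $M \to [0,C_{1}]$. There are constants $r \geq 2C_{1}$ and $\alpha,\kappa > 0$, a subgroup $F'$, and an $E$--equivariant family of Riemannian metrics $\mathbf{g}_{x}$ on the sets $Z_{x}$, such that the following hold for all $x \in F$ and $h \in \calH$.
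\begin{enumerate}
\item\label{t:isom} If $b \in B'$ and $d_{b}(x,z) \leq 10r^{2}$, then $|\bar z - \bar x|_{b}^{2} = d_{b}(x,z)$.
\item\label{t:agree} If $(b,y) \in Z_{x} \cap Z_{x'}$ and $d_{b}(x,x') \leq C_{1}^{2}$, then $\mathbf{g}_{x} = \mathbf{g}_{x'}$ near $(b,y)$.
\item\label{t:curv} The sectional curvature of $\mathbf{g}_{x}$ is at most $-\kappa$.
\item\label{t:convex} The set $D(x,h)$ lies in $Z_{x}$, and it contains every geodesic segment of $Z_{x}$ whose endpoints it contains.
\item\label{t:flow} Suppose $(b,y) \in D(x,h)$. If $b'$ lies on the shortest path from $b$ to $B$ and $\psi(b') \geq r^{2}/2$, then $(b',y) \in D(x,h)$.
\end{enumerate}
\end{proposition}

The metrics will have the form
\begin{equation}\label{eq:metric}
\mathbf{g}_{x} = \bigl(\epsilon^{-2} + 2W_{x}(b,y)\bigr)\,\mathbf{g}_{M} \;\oplus\; \bigl(G_{b} + K\epsilon^{2}\,\Theta_{x}(b,y)\bigr),
\end{equation}
with $K$ large and $\epsilon$ small. The function $W_{x}$ corrects the curvature of planes that mix base and fiber directions. The field of quadratic forms $\Theta_{x}$ corrects the curvature of planes in the fiber.

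\subsection{Two correction terms}\label{subsec:corrections}

In the next lemma all derivatives are taken in the variable $y \in \Aff$, with $b$ fixed.

\begin{lemma}\label{lem:corrections}
There is a uniform constant $C_{2}$ with the following property. Let $r \geq 2C_{1}$, and suppose that the girth is sufficiently large in terms of $r$. Then there are $E$--equivariant families of smooth functions $W_{x}$ on $M \times \Aff$, and of smooth fields $\Theta_{x}$ of quadratic forms on $V$ defined near the closure of $Z_{x}$, such that for $b \in B'$:
\begin{enumerate}
\item[(a)] $\Hess W_{x} + q_{b} \geq \frac{c}{8} G_{b}$ at every point $(b,y)$;
\item[(b)] $|dW_{x}(U)| \leq C_{2}|U|_{b}$ at the point $(b,\bar x)$, for all $U \in V$;
\item[(c)] $\rho(\Theta_{x})(U,U') \leq -\frac12 |U \wedge U'|_{b}^{2}$ for all $U,U' \in V$; and
\item[(d)] if $(b,y) \in Z_{x} \cap Z_{x'}$ and $d_{b}(x,x') \leq C_{1}^{2}$, then $W_{x} = W_{x'}$ and $\Theta_{x} = \Theta_{x'}$ near $(b,y)$.
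\end{enumerate}
\end{lemma}

\begin{proof}
For each $j$ we construct $W_{j,x}$ and $\Theta_{j,x}$ depending only on $y$. Then we set
\[
W_{x} = \sum_{j}\theta_{j}(b)W_{j,x}, \qquad \Theta_{x} = \sum_{j}\theta_{j}(b)\Theta_{j,x}.
\]
By \eqref{eq:net}, property (d) will hold provided that the terms for $x$ and $x'$ agree on $\{|y - \bar x|_{j} < 3r\}$ whenever $d_{j}(x,x') \leq 2C_{1}^{2}$.

Let $R$ be large in terms of $r$, as specified below, and let the girth exceed $2K_{0}R$. Put $q_{j}^{-} = q_{b_{j}} - \frac{c}{2}G_{j}$. If $d_{j}(x,z) = t^{2} \leq 2R$, then \eqref{eq:weights}, \eqref{eq:girth} and \eqref{eq:compare} give
\begin{equation}\label{eq:pairs}
|\bar z - \bar x|_{j} = t, \qquad q_{j}^{-}(\bar z - \bar x) \geq \tfrac{c}{2}t^{2} - C_{0}.
\end{equation}

\emph{The potential.} Define
\[
W^{0}_{j,x}(y) = \max\bigl\{ -\tfrac12\, q_{j}^{-}(y - \bar z) \;:\; z \in F,\ d_{j}(x,z) \leq R \bigr\}.
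\]
The function $W^{0}_{j,x}(y) + \frac12 q_{j}^{-}(y - \bar x)$ is a maximum of affine functions, so it is convex. Let $W_{j,x}$ be the convolution of $W^{0}_{j,x}$ with a smooth probability density that is radial for $G_{j}$ and supported in the unit ball. We use the same radial profile for all $j$. Then $\Hess W_{j,x} \geq -q_{j}^{-}$. For $b \in \supp\theta_{j}$, \eqref{eq:net} gives $q_{b} - q_{j}^{-} \geq \frac{c}{4}G_{j} \geq \frac{c}{8}G_{b}$. This proves (a).

There is a uniform $K_{1}$ such that $|q_{j}^{-}(U,U')| \leq K_{1}|U|_{j}|U'|_{j}$. If $|y - \bar x|_{j} \leq s$ and $d_{j}(x,z) = t^{2} \leq 2R$, then by \eqref{eq:pairs}
\[
q_{j}^{-}(y - \bar z) - q_{j}^{-}(y - \bar x) \geq \tfrac{c}{2}t^{2} - C_{0} - 2K_{1}st .
\]
The right side is positive when $t > K_{2}(s+1)$, for a uniform $K_{2}$. So the term of such a $z$ is smaller than the term of $x$, and it does not affect the maximum.

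Taking $s = 1$, we see that $W^{0}_{j,x}$ has a uniform Lipschitz constant on the unit ball about $\bar x$. This proves (b). Now take $s = 3r+1$, and require $R \geq K_{2}^{2}(3r+2)^{2} + 2C_{1}^{2}$. If $d_{j}(x,x') \leq 2C_{1}^{2}$, the index sets for $x$ and $x'$ both lie in the ball of radius $2R$ about $x$. Both contain the ball of radius $K_{2}^{2}(s+1)^{2}$ about $x$. Hence $W^{0}_{j,x} = W^{0}_{j,x'}$ on $\{|y - \bar x|_{j} \leq 3r+1\}$, and the convolutions agree where required.

\emph{The fiber term.} Put $k_{x} = |y - \bar x|_{j}^{2}\,G_{j}$. A direct computation gives $\rho(k_{x})(U,U') = -2|U \wedge U'|_{j}^{2}$. The difference $k_{z} - k_{x}$ equals $\lambda G_{j}$ for an affine function $\lambda$, and every such field is of the form $\mathsf{D}\omega$. Indeed, choose an origin, identify vectors with $1$--forms using $G_{j}$, and write $\lambda(y) = \lambda_{0} + \I{u,y}$. Then $\omega = \frac12\lambda(y)\,y - \frac14|y|^{2}u$ works.

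Choose a solution $\omega_{xz}$ for each edge $(x,z)$ of a Cayley tree of $F$, equivariantly under $F$, and add these solutions along geodesics. We obtain an $F$--equivariant family of $1$--forms on $\Aff$, indexed by all pairs, such that
\[
\omega_{xz} + \omega_{zz'} = \omega_{xz'}, \qquad \mathsf{D}\omega_{xz} = k_{z} - k_{x}.
\]

Let $\beta \geq 0$ be smooth and positive exactly on $(-\infty,16r^{2})$. On $\{|y - \bar x|_{j} < 4r\}$, let $\chi_{z}$ be the partition of unity obtained by normalizing the functions $\beta(|y - \bar z|_{j}^{2})$ with $d_{j}(x,z) \leq R$. Define
\[
\Theta_{j,x} = k_{x} + \mathsf{D}\Bigl( \sum_{z} \chi_{z}\,\omega_{xz} \Bigr).
\]
Since $\rho \circ \mathsf{D} = 0$, property (c) follows from \eqref{eq:net}.

Require also $R \geq 64r^{2} + 2C_{1}^{2}$. By \eqref{eq:pairs}, among the $z$ with $d_{j}(x,z) \leq 2R$, only those with $d_{j}(x,z) < 64r^{2}$ can give a nonzero function. So if $d_{j}(x,x') \leq 2C_{1}^{2}$, the partitions of unity for $x$ and $x'$ coincide on $\{|y - \bar x|_{j} < 3r\}$. On this set
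\[
\Theta_{j,x'} - \Theta_{j,x} = k_{x'} - k_{x} + \mathsf{D}\omega_{x'x} = 0 .
\]

Finally, we choose the forms $\omega_{xz}$ for one index $j$ in each $\Gamma$--orbit and transport them to the other indices. All other steps of the construction are canonical, so both families are $E$--equivariant.
\end{proof}

\subsection{Curvature and convexity}\label{subsec:curvature}

\begin{proof}[Proof of Proposition~\ref{prop:tubes}]
\emph{Choice of constants.} There is a constant $C_{3}$, depending on $\calH$, such that $\Hess (r+h)^{2} \leq C_{3}r\,\mathbf{g}_{M}$ on $B'$ for all $r \geq 1$ and $h \in \calH$. Fix $r \geq 2C_{1}$ so large that
\begin{equation}\label{eq:r}
\tfrac{c}{4}s^{2} - 2C_{2}s + t - C_{3}r \geq 1 \qquad \text{whenever } s,t \geq 0 \text{ and } s^{2} + t \geq r^{2}.
\end{equation}
This is possible before choosing $F'$ because $C_{2}$ is uniform.

Next choose $\alpha$ so large that $\psi > 4r^{2}$ on $\partial B'$. Then $D(x,h) \subset Z_{x}$. Suppose $b$ moves toward $B$ at unit speed, with $y$ fixed. Then $\psi$ decreases at rate at least $3\alpha^{1/3}\psi^{2/3}$. On $Z_{x}$, the function $|y - \bar x|_{b}^{2} - (r+h(b))^{2}$ changes at a rate that is bounded independently of $\alpha$ and $F'$, by \eqref{eq:compare}. Increasing $\alpha$ therefore gives \eqref{t:flow}.

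Now choose $F'$ with girth large enough for \eqref{t:isom} and for Lemma~\ref{lem:corrections}, and define $\mathbf{g}_{x}$ by \eqref{eq:metric}. Equivariance and \eqref{t:agree} follow from that lemma. It remains to choose $K$ and then $\epsilon$. The group $E$ is transitive on $F$, and the stabilizer of $x$ acts cocompactly on the closure of $Z_{x}$. So $\mathbf{g}_{x}$ is positive definite for small $\epsilon$, and the error terms below are bounded independently of the point. From now on constants may depend on $F'$. We drop the subscript $x$ from $\mathbf{g}$, $W$ and $\Theta$.

\emph{Coordinates.} Fix $(b,y) \in Z_{x}$. Use the coordinates $\sigma \mapsto \exp_{b}(\epsilon \sigma)$ on $M$, where $\sigma \in T_{b}M = \RR^{m}$. Norms and inner products now refer to the Euclidean metric on $\RR^{m}$ and to $G = G_{b}$ on $V$. Their direct sum differs from $\mathbf{g}$ at our point by $O(\epsilon^{2})$.

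For $X,X' \in \RR^{m}$, let $G_{X}$ and $G_{XX'}$ be the first and second derivatives of the family $G$ in unscaled normal coordinates at $b$. Define a self-adjoint operator $S_{X}$ on $V$ by $2\I{S_{X}U,U'} = G_{X}(U,U')$. Indices $i,l$ refer to an orthonormal basis of $\RR^{m}$. We claim that for all $U_{1},\ldots,U_{m} \in V$,
\begin{equation}\label{eq:CS}
\tfrac12 \sum_{i,l} G_{il}(U_{i},U_{l}) - \Bigl| \sum_{i} S_{i}U_{i} \Bigr|^{2} \geq \sum_{i} q_{b}(U_{i}).
\end{equation}
To see this, put $U^{v} = \sum_{i} (\partial_{i}a_{v})U_{i}$. Diagonalizing $\Hess a_{v}$ for each $v$ gives
\[
\tfrac12 \sum_{i,l} G_{il}(U_{i},U_{l}) = \sum_{v} G_{v}(U^{v}) + \sum_{v,i,l} a_{v}(\partial_{i}\partial_{l}a_{v})\,G_{v}(U_{i},U_{l}) \geq \sum_{v} G_{v}(U^{v}) + \sum_{i} q_{b}(U_{i}).
\]
On the other hand, $\I{\sum_{i} S_{i}U_{i},U} = \sum_{v} G_{v}(U^{v},a_{v}U)$ for every $U \in V$. By the Cauchy--Schwarz inequality, $|\sum_{i} S_{i}U_{i}|^{2} \leq \sum_{v} G_{v}(U^{v})$. This proves the claim.

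\emph{Curvature.} Let $\xi = X + U$ and $\xi' = X' + U'$ be orthonormal in $\RR^{m} \oplus V$, and put $U_{i} = X_{i}U' - X'_{i}U$. Then
\begin{equation}\label{eq:area}
1 = |X \wedge X'|^{2} + \sum_{i}|U_{i}|^{2} + |U \wedge U'|^{2}.
\end{equation}
A second derivative of $\mathbf{g}$ taken once in the base and once in the fiber is $O(\epsilon^{3})$. The other second derivatives give
\[
\epsilon^{-2}\rho(\mathbf{g})(\xi,\xi') = -|X \wedge X'|^{2} - \sum_{i}\Hess W(U_{i}) - \tfrac12\sum_{i,l} G_{il}(U_{i},U_{l}) + K\rho(\Theta)(U,U') + O(\epsilon).
\]
Here the first term is the curvature of $M$.

Up to $O(\epsilon^{2})$, the vector $\Ch(\xi,\xi')$ has fiber component $\epsilon(S_{X}U' + S_{X'}U)$ and base components $-\epsilon\I{S_{i}U,U'}$. In the last two terms of \eqref{eq:curvature}, the base components contribute $\epsilon^{2}$ times
\[
\sum_{i} \bigl( \I{S_{i}U,U'}^{2} - \I{S_{i}U,U}\I{S_{i}U',U'} \bigr) \leq C_{4}|U \wedge U'|^{2}.
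\]
The fiber components contribute $\epsilon^{2}$ times
\[
|S_{X}U' + S_{X'}U|^{2} - 4\I{S_{X}U,S_{X'}U'} = \Bigl|\sum_{i} S_{i}U_{i}\Bigr|^{2} + 4\bigl( \I{S_{X}U',S_{X'}U} - \I{S_{X}U,S_{X'}U'} \bigr).
\]
The last summand is alternating in $(X,X')$ and in $(U,U')$, so it is at most $C_{4}|X \wedge X'|\,|U \wedge U'|$. The constant $C_{4}$ can be chosen independently of $K$ and $\epsilon$.

Combining these estimates with \eqref{eq:CS} and Lemma~\ref{lem:corrections}(a),(c), we find
\[
\epsilon^{-2}\sec(\xi,\xi') \leq -|X \wedge X'|^{2} - \tfrac{c}{8}\sum_{i}|U_{i}|^{2} - \bigl(\tfrac{K}{2} - C_{4}\bigr)|U \wedge U'|^{2} + C_{4}|X \wedge X'|\,|U \wedge U'| + O(\epsilon).
\]
Fix $K = (C_{4}+1)^{2}$. By \eqref{eq:area}, the right side is then at most $-c/8 + O(\epsilon)$. This proves \eqref{t:curv} for small $\epsilon$, with $\kappa = c\epsilon^{2}/16$.

\emph{Convexity.} Let $\ell$ range over the zero function and the hyperbolic sines of signed distances to hyperplanes for which $B \subseteq \{\ell \leq 0\}$. These functions are linear. With $\ell_{+} = \max\{\ell,0\}$ we have $\psi = \max_{\ell}\alpha\ell_{+}^{3}$. So $D(x,h)$ is the intersection of the sets $\{\Phi_{\ell} \leq 0\}$, where
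\[
\Phi_{\ell} = |y - \bar x|_{b}^{2} + u(b), \qquad u = \alpha\ell_{+}^{3} - (r+h)^{2}.
\]
The function $u$ is $C^{2}$, and its first two derivatives on $B'$ are bounded independently of $\ell$.

Put $w = y - \bar x$ and $\xi = X + U$. Write $\approx$ for equality up to $O(\epsilon^{2})(|U|^{2} + \epsilon^{2}|X|^{2})$. We have
\[
\partial_{\xi}^{2}\Phi_{\ell} = 2|U|^{2} + 8\epsilon\I{S_{X}w,U} + \epsilon^{2}G_{XX}(w) + \epsilon^{2}\Hess u(X).
\]
The fiber component of $\Ch(\xi,\xi)$ is $\approx 2\epsilon S_{X}U - \epsilon^{2}|X|^{2}\nabla W$, with the gradient taken in the fiber. The base component is $O(\epsilon|U|^{2} + \epsilon^{2}|X||U| + \epsilon^{3}|X|^{2})$, and $d\Phi_{\ell}$ is $O(\epsilon)$ on base vectors. Therefore
\[
\Hess\Phi_{\ell}(\xi) \approx 2|U + \epsilon S_{X}w|^{2} + \epsilon^{2}\Bigl[ G_{XX}(w) - 2|S_{X}w|^{2} + 2\,dW(w)|X|^{2} + \Hess u(X) \Bigr].
\]

Integrating Lemma~\ref{lem:corrections}(a) along the segment from $\bar x$ to $y$ and using (b) gives $q_{b}(w) + dW(w) \geq \frac{c}{8}|w|^{2} - C_{2}|w|$. By \eqref{eq:CS} and \eqref{eq:linear}, the bracket is thus at least
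\[
\bigl( \tfrac{c}{4}|w|^{2} - 2C_{2}|w| + \alpha\ell_{+}^{3} - C_{3}r \bigr)|X|^{2}.
\]
Where $\Phi_{\ell} \geq 0$, this is at least $|X|^{2}$ by \eqref{eq:r}. The form $2|U + \epsilon S_{X}w|^{2} + \epsilon^{2}|X|^{2}$ dominates a fixed positive multiple of $|U|^{2} + \epsilon^{2}|X|^{2}$. So for small $\epsilon$, the Hessian of $\Phi_{\ell}$ is positive definite wherever $\Phi_{\ell} \geq 0$. Hence $\Phi_{\ell}$ cannot attain a positive maximum in the interior of a geodesic segment. This proves \eqref{t:convex}.
\end{proof}


\section{Gluing the tubes}\label{sec:gluing}

Theorem~\ref{th:combination} follows from Proposition~\ref{prop:tree} and the next result, whose proof occupies this section.

\begin{theorem}\label{th:criterion}
If there is a convex system of weights, then $E$ acts properly and cocompactly by isometries on a proper, finite dimensional $\CAT(-1)$ space.
\end{theorem}

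\subsection{Frames}\label{subsec:frames}

A \emph{frame} is a tuple $w = (w_{i})$, indexed by $i \in \{\pm 1,\ldots,\pm N\}$, such that $w_{1},\ldots,w_{N}$ is a basis of $F$ and $w_{-i} = w_{i}^{-1}$. Its Cayley tree $T(w)$ has edges $\{x,xw_{i}\}$. By Nielsen's theorem, any two frames are related by finitely many moves of two kinds.
\begin{itemize}
\item A \emph{slide of $i$ over $l$}, where $l \neq \pm i$, replaces $w_{i}$ by $w_{i}w_{l}$ and $w_{-i}$ by the inverse of this element.
\item An \emph{inversion} exchanges $w_{i}$ and $w_{-i}$.
\end{itemize}

Take a Cayley tree of $\Gamma$ and assign frames to its vertices equivariantly. For each orbit of edges, choose a sequence of moves relating the frames at the two endpoints. Represent these moves by disjoint closed intervals of positive length in the interior of the edge, placed in order and equivariantly. Each component of the complement of the intervals then carries one frame. On an interval we allow both the frame before the move and the frame after it.

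Since $\Gamma$ acts freely and properly on $B$, there is an equivariant continuous map from $B$ to this tree. Precompose it with the nearest point projection $M \to B$, and call the result $p$. A frame is \emph{valid at $b \in M$} if it is allowed at $p(b)$. Every point of $M$ has a neighborhood on which some fixed frame is valid.

By cocompactness there is $C_{1} \geq 1$ such that
\begin{equation}\label{eq:edges}
d_{b}(x,xw_{i}) \leq C_{1}^{2} \qquad \text{whenever $b \in B'$ and $w$ is valid at $b$.}
\end{equation}
The finitely many orbits of intervals determine disjoint closed subsets of the manifold $\Gamma \backslash M$. We can therefore choose smooth invariant functions $h_{i} \colon M \to [0,C_{1}]$, for $i = \pm 1,\ldots,\pm N$, with the following values.
\begin{itemize}
\item If $p(b)$ lies in the interval of a slide of $i$, then $h_{i}(b) = 0$ and $h_{i'}(b) = C_{1}$ for all $i' \neq i$.
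\item If $p(b)$ lies in the interval of an inversion, then $h_{i}(b) = 0$ for all $i$.
\end{itemize}
Apply Proposition~\ref{prop:tubes} to the set $\calH$ consisting of the functions $h_{i}$ and the constant $C_{1}$.

\subsection{The space}\label{subsec:space}

Put $D_{x} = D(x,C_{1})$, and write $(x;b,y)$ for a point of the disjoint union $\bigsqcup_{x \in F} D_{x}$. If $w$ is valid at $b$, we identify
\begin{equation}\label{eq:glue}
(x;b,y) \sim (xw_{i};b,y) \qquad \text{whenever } (b,y) \in D(x,h_{i}) \cap D(xw_{i},h_{-i}).
\end{equation}
We call this intersection the \emph{gluing set} of the edge $\{x,xw_{i}\}$.

\begin{lemma}\label{lem:moves}
The equivalence relation generated by \eqref{eq:glue} over $b$ does not depend on the choice of a frame valid at $b$.
\end{lemma}

\begin{proof}
An inversion changes neither the tree nor, over $b$, the gluing sets. Consider a slide of $i$ over $l$. By \eqref{eq:edges} and Proposition~\ref{prop:tubes}\eqref{t:isom}, we have $|\bar z - \bar x|_{b} \leq C_{1}$ for $z = xw_{i}$ and for $z = xw_{i}w_{l}$. The triangle inequality shows that $D(x,0) \subseteq D(z,C_{1})$ over $b$ for both values of $z$.

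So over $b$, the edge with label $i$ at $x$ has gluing set $D(x,0)$ in both frames. Along this set, the old frame identifies sheet $x$ with sheet $xw_{i}$, and the new frame identifies it with sheet $xw_{i}w_{l}$. The edge $\{xw_{i},xw_{i}w_{l}\}$ belongs to both trees, and its gluing set over $b$ contains $D(x,0)$. Hence each of the two identifications implies the other. The edges with labels other than $\pm i$ are unchanged.
\end{proof}

Let $\mathbf{X}$ be the quotient of $\bigsqcup_{x} D_{x}$ by this relation. Give it the quotient pseudometric obtained from the path metrics of the tubes $(D_{x},\mathbf{g}_{x})$. The group $E$ acts on $\mathbf{X}$ by isometries.

\begin{lemma}\label{lem:local}
The space $\mathbf{X}$ is a proper, finite dimensional length space that is locally $\CAT(-\kappa)$. The action of $E$ is proper and cocompact.
\end{lemma}

\begin{proof}
Fix $(x;b,y)$ and a frame $w$ that is valid near $b$. The elements $z$ with $(z;b,y) \sim (x;b,y)$ span a subtree $\Sigma$ of $T(w)$. Each of them satisfies $|\bar z - \bar x|_{b} \leq 2(r + C_{1}) \leq 3r$. We claim that
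\begin{equation}\label{eq:class}
d_{b}(x,z) \leq 9r^{2} \qquad \text{for all vertices } z \in \Sigma .
\end{equation}
If this holds for one vertex, then any neighbor $z$ of that vertex in $\Sigma$ satisfies $d_{b}(x,z) \leq 10r^{2}$ by \eqref{eq:edges}. Proposition~\ref{prop:tubes}\eqref{t:isom} then gives $d_{b}(x,z) = |\bar z - \bar x|_{b}^{2} \leq 9r^{2}$. The claim follows by induction, and so $\Sigma$ is finite.

By Proposition~\ref{prop:tubes}\eqref{t:agree}, the metrics $\mathbf{g}_{z}$ for $z \in \Sigma$ agree near $(b,y)$. Choose a closed ball $O$ about $(b,y)$ in this common metric, so small that:
\begin{itemize}
\item $O$ is convex and $\CAT(-\kappa)$;
\item $w$ is valid on the projection of $O$ to $M$; and
\item $O$ misses the gluing sets of the finitely many edges that leave $\Sigma$.
\end{itemize}
By Proposition~\ref{prop:tubes}\eqref{t:convex}, the sets $O \cap D_{z}$ for $z \in \Sigma$ are compact and convex. So are the intersections of $O$ with the gluing sets of the edges of $\Sigma$. Glue the sets $O \cap D_{z}$ one at a time, following the tree $\Sigma$. By Section~\ref{subsec:cat}, the result is a compact, finite dimensional $\CAT(-\kappa)$ space.

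A chain in $\mathbf{X}$ that starts at $(x;b,y)$ and is shorter than the radius of $O$ stays in these pieces. So a small ball about our point in $\mathbf{X}$ is isometric to the corresponding ball in the glued space. It follows that the pseudometric is a length metric inducing the quotient topology, and that $\mathbf{X}$ is locally compact and locally $\CAT(-\kappa)$. The space is connected because all gluing sets are nonempty over $B$.

The group $\Gamma$ acts cocompactly on $D_{1}$, so $E$ acts cocompactly on $\mathbf{X}$. Hence $\mathbf{X}$ is complete, and it is proper by the Hopf--Rinow theorem.

Finally, suppose that $e \in E$ moves a given compact subset of $D_{x}$ so that it meets a given compact subset of $D_{x'}$ in $\mathbf{X}$. There are finitely many possibilities for the image of $e$ in $\Gamma$, since $\Gamma$ acts properly on $M$. By \eqref{eq:class}, there are finitely many possibilities for $e \cdot x$. These two pieces of data determine $e$, so the action is proper.
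\end{proof}

\begin{lemma}\label{lem:sc}
The space $\mathbf{X}$ is simply connected.
\end{lemma}

\begin{proof}
Let $B_{1} = \{\psi \leq r^{2}/2\}$. This is a convex metric neighborhood of $B$. Let $\mathbf{X}_{1}$ be the part of $\mathbf{X}$ over $B_{1}$. Move $b$ along the shortest path to $B$ until it reaches $B_{1}$, keeping $x$ and $y$ fixed. This motion does not change $p(b)$, and it preserves tubes and gluing sets by Proposition~\ref{prop:tubes}\eqref{t:flow}. So it defines a deformation retraction of $\mathbf{X}$ onto $\mathbf{X}_{1}$. It now suffices to find a section over $\mathbf{X}_{1}$ of the universal covering of $\mathbf{X}$.

The part of $D_{x}$ over $B_{1}$ is homeomorphic to the product of $B_{1}$ with a ball, so its map to $\mathbf{X}$ lifts. Fix a lift $s_{1}$ for $x = 1$. Call a family of lifts $(s_{x})_{x \in F}$ that extends this choice \emph{coherent at $b \in B_{1}$} if it respects the equivalence relation over $b$.

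Let $w$ be valid at $b$. Over $b$, the gluing set of an edge $\{x,x'\}$ of $T(w)$ is an intersection of two Euclidean balls, so it is connected. It contains both $\bar x$ and $\bar x'$, because $C_{1}^{2} + r^{2}/2 \leq r^{2}$. Thus coherence at $b$ amounts to one condition $s_{x}(b,\bar x) = s_{x'}(b,\bar x)$ for each edge. As $T(w)$ is a tree, exactly one family is coherent at $b$.

If $w$ is valid on a connected neighborhood of $b$ in $B_{1}$, then by uniqueness of lifts the same family is coherent throughout that neighborhood. Since $B_{1}$ is connected, one family is coherent everywhere. It defines the required section.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:criterion}]
By Lemmas~\ref{lem:local} and~\ref{lem:sc} and the Cartan--Hadamard theorem, $\mathbf{X}$ is $\CAT(-\kappa)$. Rescaling the metric makes it $\CAT(-1)$.
\end{proof}


\section{Proofs of the main theorems}\label{sec:proof}

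Fix a basis $A$ of $F$, with cyclically reduced length $\|\cdot\|$. For $\gamma \in \Out(F)$ write $\|g\|_{\gamma} = \|\gamma^{-1}(g)\|$. This is the cyclically reduced length in the image of $A$ under any representative of $\gamma$. We say that a pair $\gamma,\gamma'$ \emph{$\Lambda$--flares} if $\max\{\|g\|_{\gamma},\|g\|_{\gamma'}\} \geq \Lambda\|g\|$ for all $g \in F$.

\begin{lemma}\label{lem:schottky}
Let $\gamma_{1},\ldots,\gamma_{k} \in \Out(F)$. Suppose that every two different entries of the list $\gamma_{1}^{\pm 1},\ldots,\gamma_{k}^{\pm 1}$ form a pair that $\Lambda_{2k}$--flares. Then the $\gamma_{i}$ freely generate a subgroup with $\CAT(-1)$ extension.
\end{lemma}

\begin{proof}
Let a free group of rank $k$ act on $F$ by representatives of the $\gamma_{i}$. Its Cayley tree, with the basis $\gamma(A)$ at the vertex $\gamma$, is a $(2k,\Lambda_{2k})$--flaring tree. Apply Theorem~\ref{th:combination} and Section~\ref{subsec:extensions}.
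\end{proof}

\subsection{Independent atoroidal elements}

\begin{proof}[Proof of Theorem~\ref{th:powers}]
Part (1) follows from Proposition~\ref{prop:cyclic} and Theorem~\ref{th:criterion}.

For (2) we use the following consequence of north-south dynamics \cite[Theorem~4.2 and Lemma~4.3]{CU}. Let $\varphi$ be atoroidal, let $U$ be a neighborhood of $\Delta_{-}(\varphi)$, and let $\Lambda > 0$. Then for all large $n$, we have $\|\varphi^{n}(g)\| \geq \Lambda\|g\|$ for every $g$ whose projectivized counting current lies outside $U$.

Choose pairwise disjoint neighborhoods of the $2k$ simplices, and apply this statement to each $\varphi_{i}^{\pm 1}$ with $\Lambda = \Lambda_{2k}$. A counting current lies in at most one of the neighborhoods. So for large $n_{i}$, each conjugacy class is stretched by a factor of at least $\Lambda_{2k}$ under all but at most one of the elements $\varphi_{i}^{\pm n_{i}}$. Now apply Lemma~\ref{lem:schottky}.
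\end{proof}

\subsection{Random subgroups}

Let $\calF$ be the free factor graph and let $o \in \calF$ be a basepoint. The space $\overline{\calF} = \calF \cup \partial\calF$ is separable and metrizable. We need the following results.
\begin{enumerate}
\item Points of $\partial\calF$ are classes of arational trees, where two trees are equivalent if they have the same dual lamination. If a sequence in Outer space projects to a sequence converging to $\xi \in \partial\calF$, then each of its accumulation points in compactified Outer space is an arational tree in the class $\xi$~\cite{BR}. We call $\xi$ \emph{free} if $F$ acts freely on these trees.
\item The intersection form $\I{T,\eta}$ between very small trees and currents is continuous~\cite{KL09}. It vanishes exactly when the support of $\eta$ lies in the dual lamination of $T$~\cite{KL10}.
\item A free arational tree is indecomposable~\cite{Rey}. Its dual lamination has a unique minimal sublamination and is the diagonal closure of that sublamination~\cite{CHR}.
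\item For $\nu$ as in Theorem~\ref{th:random}, almost every sample path converges to a free point of $\partial\calF$, and the hitting measure has no atoms~\cite{Hor}. The same holds for the reflected measure.
\end{enumerate}

\begin{lemma}\label{lem:boundary}
Let $\xi \neq \xi'$ be free points of $\partial\calF$ and let $\Lambda > 0$. There are neighborhoods $U$ of $\xi$ and $U'$ of $\xi'$ such that the pair $\gamma,\gamma'$ $\Lambda$--flares whenever $\gamma o \in U$ and $\gamma' o \in U'$.
\end{lemma}

\begin{proof}
Otherwise there are sequences with $\gamma_{n}o \to \xi$ and $\gamma'_{n}o \to \xi'$, and elements $g_{n}$ such that both $\|g_{n}\|_{\gamma_{n}}$ and $\|g_{n}\|_{\gamma'_{n}}$ are less than $\Lambda\|g_{n}\|$. Pass to a subsequence along which the counting currents of the $g_{n}$, divided by $\|g_{n}\|$, converge to a nonzero current $\eta$. By (1), we may also assume that rescaled length functions $\lambda_{n}^{-1}\|\cdot\|_{\gamma_{n}}$ converge to the length function of a tree $T$ in the class $\xi$.

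The tree $T$ has arbitrarily small translation lengths, so $\lambda_{n} \to \infty$. By (2), $\I{T,\eta} = 0$. In the same way $\I{T',\eta} = 0$ for a tree $T'$ in the class $\xi'$. Both dual laminations therefore contain the support of $\eta$. By (3) they are equal, which contradicts $\xi \neq \xi'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:random}]
Let $\gamma_{n},\gamma'_{n}$ be two different entries in the list of generators of $\Gamma_{n}$ and their inverses. We claim that $(\gamma_{n}o,\gamma'_{n}o)$ converges in distribution to a product of two hitting measures.

If the entries come from different walks, this follows from (4) and independence. If $\gamma_{n}$ is the position of one walk and $\gamma'_{n} = \gamma_{n}^{-1}$, write $\gamma_{n} = u_{n}v_{n}$, where $u_{n}$ is the product of the first $\lfloor n/2 \rfloor$ increments. In a compatible metric on $\overline{\calF}$, the distance from $\gamma_{n}o$ to $u_{n}o$ tends to zero in probability by (4). So does the distance from $\gamma_{n}^{-1}o$ to $v_{n}^{-1}o$, by (4) for the reflected measure. The elements $u_{n}$ and $v_{n}$ are independent, and the claim follows.

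The limiting measure is concentrated on pairs of distinct free points. By Lemma~\ref{lem:boundary}, these pairs lie in an open subset of $\overline{\calF} \times \overline{\calF}$ on which $\Lambda_{2k}$--flaring holds. The portmanteau theorem shows that the pair $\gamma_{n},\gamma'_{n}$ $\Lambda_{2k}$--flares with probability tending to $1$. There are finitely many pairs to consider, so Lemma~\ref{lem:schottky} completes the proof.
\end{proof}

\subsection{Subgroups of bounded rank}

From now on $\Gamma < \Out(F)$ is any subgroup such that $E_{\Gamma}$ is hyperbolic. Then $\Gamma$ is hyperbolic~\cite{Mos96}. Fix a Cayley graph of $\Gamma$ and an integer $\delta$ such that its geodesic triangles are $\delta$--thin. We write $(\cdot \mid \cdot)$ for the Gromov product.

\begin{lemma}\label{lem:necessity}
For all $C$ and $\Lambda$ there is a constant $L(C,\Lambda)$ such that the pair $\gamma,\gamma' \in \Gamma$ $\Lambda$--flares whenever $(\gamma \mid \gamma')_{1} \leq C$ and $|\gamma|,|\gamma'| \geq L(C,\Lambda)$.
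\end{lemma}

\begin{proof}
Hyperbolicity of $E_{\Gamma}$ implies the flaring condition \cite[Proposition~5.8]{MS}. That is, there are $\lambda > 1$ and $n$ with the following property. Take two lifts to $E_{\Gamma}$ of a geodesic $\sigma \colon [-n,n] \to \Gamma$ that are sufficiently far apart in the fiber over $\sigma(0)$. Then their fiber distance over one of the two endpoints is at least $\lambda$ times as large.

Apply this to a lift and its left translate by $g^{s}$, divide by $s$, and let $s \to \infty$. We get
\[
\max\bigl\{ \|g\|_{\sigma(-n)}, \|g\|_{\sigma(n)} \bigr\} \geq \lambda\|g\|_{\sigma(0)}.
\]
By iteration, starting from any vertex of a geodesic that is at least $n$ from its ends, the length of $g$ grows by a factor of at least $\lambda$ every $n$ steps in one of the two directions. The geodesic from $\gamma$ to $\gamma'$ has a vertex within $C + \delta + 1$ of the identity. Lengths at adjacent vertices differ by a bounded factor, and the lemma follows.
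\end{proof}

We finish with the standard device of a graph of minimal length carrying a subgroup.

\begin{proof}[Proof of Theorem~\ref{th:local}]
Put $\ell_{0} = 0$, and define integers recursively by
\[
R_{j} = 18k^{2}\ell_{j} + \delta + 1, \qquad \ell_{j+1} = 6k\ell_{j} + 2R_{j} + \lceil L(R_{j},\Lambda_{2k}) \rceil .
\]
The group $\Out(F)$ is residually finite~\cite{Gro}. So $\Gamma$ has a finite index normal subgroup $\Gamma'$ with no nontrivial element of length at most $3k\ell_{3k}$. Let $H < \Gamma'$ have minimal number of generators $k' \leq k$. If $H$ is trivial, then $E_{H} = F$ is $\CAT(-1)$, so assume $k' \geq 1$.

A \emph{carrier} consists of a finite connected graph $Y$ of rank $k'$, a surjection $\pi_{1}(Y) \to H$, and an equivariant map $f$ from the vertices of the universal cover $\widetilde Y$ to $\Gamma$. The length of an edge of $Y$ is the distance between the images of the endpoints of a lift. Choose a carrier of minimal total length, and among these one with the fewest edges. Removing a vertex of valence one or two does not increase length. So either $Y$ is a single loop or all valences are at least three. In particular, $Y$ has at most $3k$ edges.

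There is therefore an index $j \leq 3k$ such that no edge has length in $(\ell_{j},\ell_{j+1}]$. Call the edges of length at most $\ell_{j}$ \emph{short}. An embedded cycle of short edges would represent a basis element of $\pi_{1}(Y)$ whose image is conjugate in $\Gamma$ to an element of length at most $3k\ell_{j}$. That image would be trivial, which contradicts the minimality of $k'$. So the short edges form a forest.

Collapse each component of this forest, and send each resulting vertex to the image of one of its old vertices, equivariantly. We obtain a carrier $Y'$ with all valences between $2$ and $2k$. The length of each remaining edge has changed by at most $6k\ell_{j}$. Thus every edge of $Y'$ is longer than $2R_{j} + L(R_{j},\Lambda_{2k})$, and the total length of $Y'$ exceeds the minimum by at most $18k^{2}\ell_{j}$.

Suppose that $(f(v') \mid f(v''))_{f(v)} \geq R_{j}$ for distinct neighbors $v',v''$ of a vertex $v$ of $\widetilde{Y}'$. Realize the edges by geodesics, equivariantly. Subdivide the two corresponding half-edges of $Y'$ at distance $R_{j}$ from their common vertex, and fold the two initial segments together. The two subdivision points are distinct, even if the half-edges belong to the same edge, so the fold is a homotopy equivalence. Their lifts next to $v$ have images at distance at most $\delta$. The result is a carrier whose total length is smaller by at least $R_{j} - \delta > 18k^{2}\ell_{j}$, which is impossible. So all of these Gromov products are less than $R_{j}$.

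Lift $\pi_{1}(Y') \to H$ to an action on $F$. To each vertex $v$ of $\widetilde{Y}'$ assign, equivariantly, the image of $A$ under a representative of $f(v)$. By Lemma~\ref{lem:necessity}, this makes $\widetilde{Y}'$ a $(2k,\Lambda_{2k})$--flaring tree. By Theorem~\ref{th:combination}, the group $F \rtimes \pi_{1}(Y')$ is $\CAT(-1)$. By Section~\ref{subsec:extensions}, it is isomorphic to $E_{H}$.
\end{proof}


\end{document}
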